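\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\su}{\mathsf{u}}

\begin{document}
\title{Fourier's law for a chain of billiards\\ with deterministic particle-disk interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a class of chains of dispersing billiards in which spinning particles exchange energy with rotating disks. The ends of the chain touch heat reservoirs at arbitrary temperatures $T_L$ and $T_R$. The bulk dynamics is deterministic, the spins do not deflect the trajectories, and no parameter is scaled with the length $N$. For all but five ratios of the moments of inertia, we prove that there is a unique absolutely continuous steady state, that its heat current is asymptotic to $\kappa(T_L-T_R)/N$ with $0<\kappa<\infty$, and that it is in local thermal equilibrium with a linear temperature profile.
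\end{abstract}

\section{Introduction}

A conductor of length $N$ held between two temperatures is expected to carry a heat current of order $1/N$, and each small piece of it is expected to be near equilibrium. Deriving this from mechanics is an old problem \cite{BLR}. Fourier's law is known for various models with noise in the bulk \cite{BO,KMP}. Diffusive transport is also known for independent particles in a Lorentz gas \cite{DN,LS}, but there no energy is exchanged and nothing thermalizes. The difficulty is to treat a deterministic exchange of energy.

Rotating disks were proposed in \cite{MLL,RKN} as a way to let billiard particles interact. Eckmann and Young \cite{EY} computed the profiles of chains of such cells under unproven assumptions on their steady states. For a single disk, Yarmola \cite{Ya} proved that the steady state exists, is unique, and mixes sub-exponentially. That proof requires every particle to return to a reservoir after each collision with the disk. It does not apply to long chains, and it does not identify the current or the temperatures.

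The closest results on deterministic heat transport are of two kinds. In \cite{DL,PDZ} the interaction is sent to zero at fixed $N$, which turns the energies into a Markov process; in \cite{PDZ} Fourier's law is then proved for that process. In \cite{BK,CLO} the dynamics stays deterministic at large scales, and the chaotic variables drive the energy without being affected by it. Bricmont and Kupiainen \cite{BK} prove diffusion for coupled maps that are small perturbations of a discrete diffusion. Canestrari, Liverani and Olla \cite{CLO} obtain the heat equation for the mean energy of a harmonic chain forced by expanding maps. Their maps are iterated at time intervals shorter than $N^{-6}$, and they single out the case of a fixed time scale as one that needs new ideas.

Here we prove Fourier's law and local thermal equilibrium for a chain of billiards with deterministic particle-disk interactions, with all parameters fixed and with an arbitrary temperature difference. Each cell contains one particle, which carries a spin. Neighboring cells share a disk, which the particles reach through windows in the boundary. The bulk dynamics is time-reversible and conserves energy and phase volume. To our knowledge, these conclusions were not previously available for any chain of interacting billiards without bulk noise or a limit of vanishing interaction.

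We make two simplifications. First, the disk exchanges energy with the spin of the particle, whereas in \cite{EY,MLL,Ya} it acts on the tangential velocity. Thus, as in \cite{BK,CLO}, the transported energy does not act back on the chaotic motion, and temperature always refers to the rotational degrees of freedom. Second, the windows are short and in general position, though their size does not depend on $N$. Fourier's law for the collision rule of \cite{MLL} remains open.

In section \ref{sect: Markov} we approximate the billiard by a Markov process that remembers about $\log N$ symbols. This rests on the towers of Young \cite{Yo} and Korepanov \cite{Ko}; Markov approximations of billiard flows were used earlier by Chernov \cite{Ch}. In section \ref{sect: Fourier} we average the covariance matrix of the angular velocities given the state of this process, as Pillet \cite{Pi} and Kang and Schenker \cite{KS} do for Schr\"odinger equations with Markovian potentials. The main step is to show that the norm lost by this averaging controls the gradients of the matrix, up to a factor $N^{o(1)}$. It uses a loop made of a stable move in one cell and an unstable move in the next, in the spirit of Brin's transitivity group \cite{Br}. A series law for resistances then removes the factor $N^{o(1)}$. In section \ref{sect: LTE} the same inequality, applied to tensors of order four, gives local equilibrium.

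\section{Settings} \label{sect: settings}

Let $Q$ be the two-dimensional torus with finitely many disjoint convex scatterers removed. We assume that their boundaries are $C^3$ with positive curvature and that free flights are bounded. Let $\mathcal M$ be the phase space of the unit-speed billiard flow in $Q$, and let $\mu$ be the normalized Liouville measure. Fix three disjoint closed arcs $\Gamma_L,\Gamma_R,\Gamma_F\subset\partial Q$ of length $2\varrho$, centered at $c_L,c_R,c_F$. We call these arcs \emph{windows}, and a collision in a window a \emph{hit}.

The chain consists of $N\ge2$ copies of $Q$. Cell $i$ contains a particle with billiard state $z_i\in\mathcal M$, spin $w_i\in\mathbb R$ and moment of inertia $I_p$. For $1\le j\le N-1$, disk $j$ has angular velocity $\omega_j$ and moment of inertia $I_d$. It is in contact with cell $j$ along $\Gamma_R$ and with cell $j+1$ along $\Gamma_L$. All reflections are specular. When a particle hits a disk, the two angular velocities undergo an elastic collision:
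$$w'=w-\frac{2I_d}{I_p+I_d}(w-\omega),\qquad \omega'=\omega+\frac{2I_p}{I_p+I_d}(w-\omega).$$
The window $\Gamma_F$ acts as a disk held at rest, so $w'=-w$ there. This breaks the conservation of angular momentum.

The window $\Gamma_L$ of cell $1$ and the window $\Gamma_R$ of cell $N$ are heat baths. A hit there replaces the spin by an independent centered Gaussian variable of variance $T_L/I_p$ or $T_R/I_p$ respectively. There is no other randomness.

Put $n=2N-1$, $x_{2i-1}=\sqrt{I_p}\,w_i$ and $x_{2j}=\sqrt{I_d}\,\omega_j$, so that the energy is $|x|^2/2$. The rules above define a Markov process $\Phi_t$ on $\mathcal M^N\times\mathbb R^n$, up to a null set of singular trajectories. Define $\gamma\in(0,\frac\pi2)$ and the linear profile $T(u)$ by
$$\cos\gamma=\frac{I_p}{I_p+I_d},\qquad T(u)=(1-u)T_L+uT_R .$$

\begin{theorem} \label{thm: main}
For every table $Q$ and almost every $(c_L,c_R,c_F)$ there is $\varrho_0>0$ such that the following holds for almost every $\varrho<\varrho_0$, all $T_L,T_R>0$ and all $\gamma\ne\frac\pi4$.
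\begin{enumerate}
\item[(i)] For every $N$, the process $\Phi_t$ has a unique absolutely continuous invariant probability measure $\mu_N$. Every absolutely continuous initial distribution converges weakly to it.
\item[(ii)] There is $\kappa\in(0,\infty)$, independent of the temperatures, such that for every $\epsilon>0$ the mean energy current $J_N$ and the temperature profile of $\mu_N$ satisfy
$$J_N=\kappa\,\frac{T_L-T_R}{N}\bigl(1+O(N^{-1/2+\epsilon})\bigr),\qquad
\max_a\Bigl|\int x_a^2\,d\mu_N-T(a/n)\Bigr|=O(N^{-1/4+\epsilon}).$$
\item[(iii)] Suppose also that $\gamma\notin\{\frac\pi8,\frac\pi6,\frac\pi3,\frac{3\pi}8\}$, and fix $q$. The total variation distance between the law of $(z,x_{a+1},\dots,x_{a+q})$ under $\mu_N$ and the Gibbs measure $\mu^{\otimes N}\otimes\mathcal N(0,T(a/n))^{\otimes q}$ tends to $0$ as $N\to\infty$, uniformly in $a$.
\end{enumerate}
\end{theorem}

Some exception in (iii) is necessary. If $\gamma=\frac\pi3$, collisions merely swap $w$ and $\omega$, and each $x_a$ is distributed as a mixture of the two bath distributions. A similar failure of local equilibrium occurs in \cite{BLY,DD}.

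Parts (i) and (ii) are proved in section \ref{sect: Fourier} and part (iii) in section \ref{sect: LTE}. Below, $C$ and $c$ are positive constants that depend neither on $N$ nor on the approximation parameter $m$.

\section{Markov approximation} \label{sect: Markov}

We describe the coding of the billiard in \ref{subsect: coding} and the approximating process in \ref{subsect: approx}. The three lemmas stated there are proved in \ref{subsect: three lemmas}.

\subsection{Coding and admissible windows} \label{subsect: coding}

Let $\cF$ be the collision map in the usual coordinates $(r,\varphi)$. Let $\mu_0$ be its invariant probability measure, proportional to $\cos\varphi\,dr\,d\varphi$, and let $\tau$ be the flight time.

\begin{theorem}[\cite{Ko,Yo}] \label{thm: coding}
There exist a countable alphabet $\mathcal A$, a probability $p$ on $\mathcal A$ with full support, a function $h:\mathcal A\to\mathbb N$ with an exponential moment, and a map $\chi$ from $(\mathcal A^{\mathbb Z},p^{\mathbb Z})$ to the collision space, with the following properties. Write $\ba=(\mathsf a_q)$ and let $S$ be the shift.
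\begin{enumerate}
\item[(a)] $\chi(S\ba)=\cF^{h(\mathsf a_0)}\chi(\ba)$. If $(\ba,l)$ is drawn from $p^{\mathbb Z}$ times counting measure, restricted to $0\le l<h(\mathsf a_0)$ and normalized, then $\cF^l\chi(\ba)$ has law $\mu_0$.
\item[(b)] $\chi(\ba)$ is the intersection of a local unstable manifold determined by the past $(\mathsf a_q)_{q<0}$ with a local stable manifold determined by the future $(\mathsf a_q)_{q\ge0}$. These leaves form two families of disjoint curves, and each leaf of one family crosses each leaf of the other exactly once.
\end{enumerate}
\end{theorem}

Indeed, Young \cite[Sect.~8]{Yo} constructs a hyperbolic product set to which $\cF$ returns with exponential tails. Korepanov \cite[Sects.~3--4]{Ko} represents the itinerary of the return map as a concatenation of independent words, again with exponential tails. Our letters are his words, and a two-sided sequence gives the forward and backward itineraries of a point of the product set.

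By \emph{excursion $q$} we mean the collisions $\cF^l\chi(S^q\ba)$, $0\le l<h(\mathsf a_q)$, together with the flights that follow them. By (b) and uniform hyperbolicity \cite{CM}, there is $\theta<1$ with the following property.

\begin{itemize}
\item[(H)] If two sequences agree at all indices $\ge q$ (respectively $<q$), then their positions and flight times at the $l$-th collision after (respectively before) the start of excursion $q$ differ by at most $C\theta^l$.
\end{itemize}

Positions and flight times extend by continuity to all sequences, and (H) persists.

Fix a letter $*$. Let $\nu_q^-(A)$ be the expected number of collisions of excursion $q$ in $A\subset\partial Q$ when the past has independent letters and the future consists of stars. Define $\nu_q^+$ with past and future exchanged. Then $\nu=\sum_q(1+q^2)^{-1}(\nu_q^-+\nu_q^+)$ is a finite measure.

\begin{definition}
The windows are called admissible if
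\begin{itemize}
\item the sequence $*^{\mathbb Z}$ has no hits;
\item for each $X\in\{L,R,F\}$ there is a word $\su_X$ such that $\cdots{*}{*}\,\su_X\,{*}{*}\cdots$ has exactly one hit, which occurs during $\su_X$ and lies in the interior of $\Gamma_X$;
\item $\nu([r-\epsilon,r+\epsilon])\le C\epsilon$ for each endpoint $r$ of a window and all $\epsilon>0$.
\end{itemize}
\end{definition}

\begin{lemma} \label{lemma: windows}
For almost every $(c_L,c_R,c_F)$ there is $\varrho_0>0$ such that the windows are admissible for almost every $\varrho<\varrho_0$.
\end{lemma}

From now on we use only admissibility. By (H) it has the following consequence for some $k_0$. Consider a stretch of letters made of stars and of words $\su_X$, with at least $2k_0$ stars on both sides of each word. Outside its first and last $k_0$ excursions, the stretch has one hit on $\Gamma_X$ for each word $\su_X$ and no other hits, whatever the surrounding letters are.

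\subsection{The approximating process} \label{subsect: approx}

Let $m$ be a large integer and $\delta=\theta^{m/4}$. We change the billiard in three ways.
\begin{itemize}
\item The letters are independent, with law $p$ conditioned on $h\le m$.
\item The positions and flight times of excursion $q$ are computed with all letters outside $[q-m,q+m]$ replaced by stars.
\item The last flight of excursion $q$ is prolonged by an independent delay $\eta_q$, uniform on $[0,\delta]$.
\end{itemize}
Property (H), for equal delays, and the consequence of admissibility still hold. Each excursion lasts at most $Cm$.

A \emph{path} consists of the letters, the delays, and the starting times $s_q$ of the excursions. We include the delays in the notation $\ba$. Paths are given their stationary law, characterized by
\begin{equation} \label{eqn: Campbell}
\E\sum_q f(S^q\ba,s_q)=\frac1{\bar\rho}\int_{\mathbb R}\E_{\mathrm{iid}}f(\ba,s)\,ds,\qquad f\ge0,
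\end{equation}
where $\bar\rho$ is the mean duration of an excursion. For $s_q\le t<s_{q+1}$, the \emph{state} at time $t$ is $(\mathsf a_{q-m},\dots,\mathsf a_{q+m},\eta_q,t-s_q)$. Given the state, the remaining letters and delays are independent with their original laws, so the state is a Markov process. Denote its kernel by $\mathcal P^t$ and its stationary law by $\pi$. Different cells follow independent paths, and $\sigma_t$ is the collection of their states.

\begin{lemma} \label{lemma: Doeblin}
Let $t_0=m^{21}$. For all $t\ge t_0$ and all initial states, $\mathcal P^t\ge(1-e^{-m})\pi$.
\end{lemma}

Hence $\mathcal P^t$ has norm at most $e^{-m}$ on mean-zero functions in $L^2(\pi)$, and so does its $N$-fold tensor power. In particular,
\begin{equation} \label{eqn: gap}
\operatorname{Var}f(\sigma_0)\le2\,\E\bigl(f(\sigma_0)-f'(\sigma_t)\bigr)^2\qquad\text{for all }f,f'\text{ and }t\ge t_0 .
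\end{equation}
The minorization also holds for the time-reversed process, since it is a lower bound on the joint law of two states.

\begin{lemma} \label{lemma: coupling}
For $t\ge m$, the stationary billiard trajectories and the approximating paths of $N$ cells can be coupled so that the following holds with probability at least $1-CNt^2e^{-cm}$. They have the same hits in each of $[-t,0]$, $[0,1]$ and $[1,t]$, in the same order in every pair of adjacent cells.
\end{lemma}

\subsection{Proofs of Lemmas \ref{lemma: windows}--\ref{lemma: coupling}} \label{subsect: three lemmas}

\textbf{Proof of Lemma \ref{lemma: windows}.}

By the Hardy--Littlewood inequality, the condition on $\nu$ holds at almost every point. It therefore holds at the endpoints for almost every $\varrho$. Almost every center avoids the finitely many positions of $*^{\mathbb Z}$. It remains to find the words.

Draw $(\ba,l)$ as in Theorem \ref{thm: coding}(a) and call $\cF^l\chi(\ba)$ the marked collision. Its position $c_1$ is uniform on $\partial Q$. Let $c_2,c_3$ be independent uniform points. Let $\ba^k$ be $\ba$ with the letters outside $[-k,k]$ replaced by stars. For $q\ne0$, $k\le\infty$ and $\epsilon\ge\theta^{|q|/2}$,
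\begin{equation} \label{eqn: near return}
\mathbb P\{\text{excursion $q$ of $\ba^k$ has a collision within $\epsilon$ of $c_1$}\}\le C\epsilon .
\end{equation}
Indeed, up to errors $C\theta^{|q|/2}$, the point $c_1$ depends only on $l$ and the letters with index in $(-|q|/2,|q|/2)$, while excursion $q$ depends only on the other letters.

Dispersing billiards have no conjugate points, so almost surely no unmarked collision of $\ba$ occurs at $c_1$. By \eqref{eqn: near return} and the Borel--Cantelli lemma, the unmarked collisions in excursion $q$ of $\ba$ are at distance at least $c(\ba)\theta^{|q|/2}$ from $c_1$.

It follows that, almost surely and for large $k$, all unmarked collisions of $\ba^k$ are farther than $\theta^{k/3}$ from $c_1$. For $|q|\le k/2$, passing from $\ba$ to $\ba^k$ moves them by at most $C\theta^{k/2}$. For $k/2<|q|\le2k$, use \eqref{eqn: near return} with $\epsilon=\theta^{k/4}$ and Borel--Cantelli. For $|q|>2k$ they are within $C\theta^k$ of the positions of $*^{\mathbb Z}$. Also, the probability that a collision with $|q|\le 2k$ comes within $\theta^{k/3}$ of $c_2$ or $c_3$ is at most $Ck\theta^{k/3}$, which is summable.

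The marked collision of $\ba^k$ is within $C\theta^k$ of $c_1$. For small $\varrho$ choose $k$ with $C\theta^k<\varrho<\theta^{k/3}$. Then $\mathsf a_{-k}\cdots\mathsf a_k$ is the required word for the window at $c_1$. By Fubini's theorem this works for almost every triple of centers and for each of its three windows. $\square$

\medbreak

\textbf{Proof of Lemma \ref{lemma: Doeblin}.}

Take two independent pasts and two independent futures with letters of law $p$. Let $\chi_{11},\chi_{12},\chi_{21},\chi_{22}$ be the points they code, and consider the temporal distance
$$\Delta=\sum_{l\in\mathbb Z}\bigl[\tau(\cF^l\chi_{11})-\tau(\cF^l\chi_{12})-\tau(\cF^l\chi_{21})+\tau(\cF^l\chi_{22})\bigr].$$
Its terms are $O(\theta^{|l|})$ by (H). Since $d\tau=\pm(\cF^*(\sin\varphi\,dr)-\sin\varphi\,dr)$, the sum telescopes to the integral of $\sin\varphi\,dr$ around the quadrilateral bounded by the four leaves. So $\Delta$ is a constant multiple of the signed $\mu_0$-measure of that quadrilateral; see \cite[Ch.~6]{CM}.

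The law of $\Delta$ is absolutely continuous. To see this, note that $\chi_*p^{\mathbb Z}\le C\mu_0$. Thus each leaf has probability zero, and almost surely the unstable leaves between the two chosen ones have probability $p_0>0$. Fix both pasts and the first future. If two choices of the second future give values of $\Delta$ within $\epsilon$, then the quadrilateral between their leaves has measure at most $C\epsilon$. The stable leaves between them therefore have probability at most $C\epsilon/p_0$. So the conditional density of $\Delta$ is at most $C/p_0$.

Now take a block of $2m$ letters in the approximating process and fix all other letters. Let $D\le Cm^2$ be the total duration of the excursions with index within $m$ of the block, without delays. Resample the two halves of the block independently, and let $\Delta_m$ be the alternating sum of the four values of $D$. Two applications of the Cauchy--Schwarz inequality give $|\E e^{i\xi D}|^4\le\E\cos(\xi\Delta_m)$.

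By (H), $\Delta_m$ is bounded, and it can be coupled with $\Delta$ so that $|\Delta_m-\Delta|\le Cm\theta^{m/2}$ outside an event of probability $Cme^{-cm}$. Therefore
$$|\E e^{i\xi D}|\le1-c\min(1,\xi^2)\qquad\text{for }|\xi|\le1/\delta .$$
For small $\xi$ this follows from $\E\Delta_m^2\to\E\Delta^2>0$. For the other $\xi$ it follows from the absolute continuity of $\Delta$ and the Riemann--Lebesgue lemma. For $|\xi|>1/\delta$, the characteristic function of a single delay is at most $\min(1-c,\,2/|\xi\delta|)$ in modulus.

Fix the initial state, with current index $0$. Beyond index $2m$ choose $J=m^{14}$ consecutive blocks, separated by $2m+1$ letters. Let $X$ be the total duration, with delays, of the excursions within $m$ of these blocks. Condition on the letters outside the blocks and on the other delays. Then $X$ is a sum of $J$ independent terms, and its density $f$ satisfies $\|f'\|_2^2\le CJ^{-3/2}$ by Plancherel's theorem. Since $0\le X\le CJm^2$,
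$$\|f'\|_1\le CmJ^{-1/4}=Cm^{-5/2}.$$

Fix a target state, with letters $\mathsf w$ and age $u$. For $q$ more than $3m$ past the last block, replace the letters in $[q-m,q+m]$ by $\mathsf w$. The starting time of excursion $q$ is then $X+r_q$. The numbers $r_q$ are fixed by the conditioning, start below $CJm^2$, tend to infinity, and satisfy $|r_{q+1}-r_q|\le C_1m^2$. Hence, for $t\ge CJm^2$,
$$\sum_qf(t-u-r_q)\ge\frac1{C_1m^2}-\|f'\|_1\ge cm^{-2}.$$
The mean of this sum bounds from below the density of the state at time $t$, relative to the product of the law of the letters and delay with $du$. The density of $\pi$ is $1/\bar\rho\le C$. So $\mathcal P^t\ge cm^{-2}\pi$ for $t\ge Cm^{16}$. Iterating $m^4$ times proves the lemma. $\square$

\medbreak

\textbf{Proof of Lemma \ref{lemma: coupling}.}

By Theorem \ref{thm: coding}(a), the stationary billiard is also described by \eqref{eqn: Campbell}. In both models, the letters and the age at time $0$ have density $1/\bar\rho$ on the set where the age is less than the duration of the current excursion. Only $Ct$ letters matter. For each of them, conditioning on $h\le m$ changes the law by at most $Ce^{-cm}$, and the duration of its excursion changes by at most $Cm\theta^m+\delta$.

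Thus the ages and these letters can be made equal in all cells, outside an event of probability $CNte^{-cm}$. Collision times and positions then differ by at most $\epsilon=Ct\delta$. The hits can differ only if a billiard collision is within $\epsilon$ of an endpoint of a window, of one of the times $-t,0,1,t$, or within time $2\epsilon$ of a collision in an adjacent cell. By stationarity and independence this has probability at most $CNt\epsilon$. $\square$

\section{Existence and Fourier's law} \label{sect: Fourier}

Each hit in the bulk acts on $x$ by an orthogonal reflection. Let $S_j$ and $S_j'$ be the reflections for hits on disk $j$ from cells $j$ and $j+1$, and let $F_j$ be the spin flip in cell $j$. Hits in non-adjacent cells commute. Let $U_{s,t}$ be the ordered product of these reflections over $(s,t]$. Let $M_{s,t}$ be the same product with, at each bath hit, the projection that annihilates the coordinate $x_1$ or $x_n$. Define
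$$Y_t=\sum_{\text{left bath hits }s\le t}(M_{s,t}e_1)(M_{s,t}e_1)^{\mathsf T},\qquad 0\le Y_t\le I .$$
At a bulk hit, $Y$ is conjugated by the reflection. At a left bath hit, its first row and column are replaced by those of $I$. At a right bath hit, its last row and column are replaced by zeros. We call these rules the \emph{matrix evolution}. The \emph{conductance} is
$$g(N)=\E\sum_{\text{right bath hits }s\in[0,1]}(Y_{s-})_{nn}.$$
By stationarity, $g(N)$ is also the mean rate at which the trace of $Y$ enters at the left bath and crosses any bond. These definitions apply both to the billiard and to the approximating process.

\subsection{Dissipation idea} \label{subsect: idea}

Conjugation preserves the Euclidean norm of $Y$, so the bulk dynamics dissipates nothing. However, the average of $Y$ given the state $\sigma_t$ loses norm each time a letter is forgotten. In the steady state this loss is compensated by the left bath, at rate $2g$. If the loss were comparable to the sum of the squared gradients of the averaged matrix, then $g$ would be of order $1/N$, as for the discrete heat equation. Proposition \ref{prop: gradient} gives this comparison up to a slowly growing factor.

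For a tensor $X$ of order $d$ on $\mathbb R^n$, let $\|X\|$ be its Euclidean norm and write $O\cdot X=O^{\otimes d}X$. For matrices, $O\cdot X=OXO^{\mathsf T}$, and a scalar $\lambda$ stands for $\lambda I$. For an interval $W$ of coordinates, let $P_W$ keep the entries of $X$ that have at least one index in $W$. Put
$$G_W(X)=\sup_{O\in SO(W)}\|O\cdot X-X\|,\qquad E_j=\{2j-1,2j,2j+1\},\qquad G_j=G_{E_j}.$$

Let $W^{+r}$ be the $r$-neighborhood of $W$. An orthogonal matrix $U$ has \emph{range} $r$ if $U_{ab}=0$ for $|a-b|>r$. In that case
\begin{equation} \label{eqn: locality}
G_W(U\cdot X)\le G_{W^{+r}}(X),\qquad \|P_W(U\cdot X)\|\le\|P_{W^{+r}}X\| .
\end{equation}
Since flight times are bounded below, $U_{s,t}$ and its inverse have range $C(1+t-s)$. Every element of $SO(W)$ is a product of at most $|W|^2$ rotations in planes of adjacent coordinates, so
\begin{equation} \label{eqn: Givens}
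G_W(X)\le|W|^2\max\{G_j(X):E_j\cap W\ne\emptyset\}.
\end{equation}

From now on we work with the approximating process, unless the billiard is mentioned. Put $H=6t_0$. We write $\Lambda$ for any factor of the form $\exp(C(\log m)^2)$, where $C$ may change from line to line.

\begin{proposition} \label{prop: gradient}
Let $d\in\{2,4\}$ and assume that $4q\gamma\notin2\pi\mathbb Z$ for $1\le q\le d$. Let $X$ and $X'$ be bounded tensors of order $d$, which are functions of $\sigma_0$ and of $\sigma_H$ respectively. Let $X_t$ start from $X$, be transformed by the reflection at each bulk hit, and make arbitrary jumps $D_s$ at bath hits. Put
$$\cD=\E\|X'-X_H\|^2+\E\sum_{s\le H}\|D_s\|^2 .$$
\begin{enumerate}
\item[(a)] $\sum_j\E\,G_j(X)^2\le\Lambda\cD$.
\item[(b)] If $P_{\{1\}}X_s=0$ right after each left bath hit, then $\E\|P_{\{1\}}X\|^2\le\Lambda\cD$. The same holds at the right end.
\item[(c)] If $X$ is a symmetric matrix, there are constants $\lambda_j$ with $\sum_j\E\|P_{E_j}(X-\lambda_j)\|^2\le\Lambda\cD$.
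\end{enumerate}
\end{proposition}

The proof is given in subsection \ref{subsect: gradient}. The condition on $\gamma$ is that of Theorem \ref{thm: main}(i),(ii) for $d=2$, and that of (iii) for $d=4$. Since $E_j$ and $E_{j+1}$ overlap, (c) implies $\sum_j(\lambda_j-\lambda_{j+1})^2\le\Lambda\cD$.

\subsection{Proof of existence} \label{subsect: existence}

Let $\psi_t=\E[M_{0,t}M_{0,t}^{\mathsf T}\mid\sigma_t]$. Apply Proposition \ref{prop: gradient} on $[t,t+H]$ with $X_s=M_{t,s}\cdot\psi_t$ and $X'=\psi_{t+H}$. Bath hits and conditional expectation are orthogonal projections, so $\cD=\E\|\psi_t\|^2-\E\|\psi_{t+H}\|^2$. By (b) and (c), $\lambda_j^2\le\Lambda N\cD$ for all $j$, and hence $\E\|\psi_t\|^2\le\Lambda N^2\cD$. Therefore
\begin{equation} \label{eqn: decay}
\E\|M_{0,t}\|^2=\E\tr\psi_t\le2n\,e^{-t/(\Lambda N^2)} .
\end{equation}

Fix $N$, take $t=m\Lambda N^2$ and let $m\to\infty$. By Lemma \ref{lemma: coupling}, $\E\|M_{0,t}\|^2\to0$ for the billiard as well. By monotonicity and stationarity, $M_{0,t}\to0$ and $M_{-t,0}\to0$ almost surely in both models. In particular, $I-Y_t$ is the sum analogous to $Y_t$ over the right bath hits.

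For the billiard, let $\mu_N$ be the measure under which $z$ has law $\mu^{\otimes N}$ and, given $z$, the vector $x$ is centered Gaussian with covariance
\begin{equation} \label{eqn: covariance}
T_LY_0(z)+T_R(I-Y_0(z)).
\end{equation}
It is absolutely continuous, and it is invariant by the matrix evolution. Its current is $J_N=\frac12(T_L-T_R)g(N)$.

Consider an absolutely continuous initial distribution, and let $f$ be the density of its $z$-marginal. Two solutions with the same $z$ and the same bath variables differ by $M_{0,t}$ applied to their initial difference. So we may replace the initial distribution by $f(z)\mu_N$. The latter converges weakly to $\mu_N$ because the billiard flow, and hence its $N$-fold product, is mixing \cite[Ch.~6]{CM}. This also gives uniqueness, and proves (i). $\square$

\medbreak

In subsections \ref{subsect: conductance} and \ref{subsect: Fourier} and in section \ref{sect: LTE} we let $N$ be large and take $m=\lceil K\log N\rceil$ with $K$ large, so that $\Lambda=N^{o(1)}$. The hits before time $-t$ contribute at most $\|M_{-t,0}\|^2$ to $\|Y_0\|$. So \eqref{eqn: decay} and Lemma \ref{lemma: coupling}, with $t=N^3$, give
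\begin{equation} \label{eqn: transfer}
\E\|Y_0^{\mathrm{billiard}}-Y_0\|+|g^{\mathrm{billiard}}(\ell)-g(\ell)|\le N^{-10}
\end{equation}
for chains of every length $2\le\ell\le N$, with the same $m$.

\subsection{Estimates for the conductance} \label{subsect: conductance}

Let $\psi(\sigma_0)=\E[Y_0\mid\sigma_0]$, and let $y_t$ be the matrix evolution started from $\psi(\sigma_0)$. By the Markov property, $y_t$ is the mean of $Y_t$ given the paths from time $0$ on, and $\psi(\sigma_t)=\E[y_t\mid\sigma_t]$.

A jump $D$ of $y$ at the right bath changes $\|y\|^2$ by $-\|D\|^2$. A jump at the left bath changes it by $2\tr D-\|D\|^2$. Since $\E\|\psi(\sigma_t)\|^2$ is constant,
\begin{equation} \label{eqn: balance}
\E\|y_t-\psi(\sigma_t)\|^2+\E\sum_{s\le t}\|D_s\|^2=2t\,g(N).
\end{equation}

Apply Proposition \ref{prop: gradient} to $y_t$, and at the left end to $y_t-I$. Put
$$\beta_j^2=\E\sup_{0\le s\le1}\|P_{E_j}(y_s-\lambda_j)\|^2 .$$
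For $s\le1$, the matrix $y_s$ is the sum of $\psi(\sigma_0)$ and of boundedly many jumps, each conjugated by a matrix of bounded range. So \eqref{eqn: locality} and \eqref{eqn: balance} give
\begin{equation} \label{eqn: gradients}
\sum_j\beta_j^2+(1-\lambda_1)^2+\lambda_{N-1}^2\le\Lambda g(N),\qquad|\lambda_j-\lambda_{j+1}|\le\beta_j+\beta_{j+1}.
\end{equation}

A hit on disk $j$ transfers at most $2\|P_{E_j}(y-\lambda_j)\|$ of trace, so $g\le C\beta_j$ for every $j$. Thus $Ng^2\le\Lambda g$. On the other hand, \eqref{eqn: gradients} and the Cauchy--Schwarz inequality give $1\le\Lambda Ng$. The same arguments apply to every length $\ell\ge2$, so
\begin{equation} \label{eqn: a priori}
\frac1{\Lambda\ell}\le g(\ell)\le\frac\Lambda\ell .
\end{equation}
For the chain of length $N$, with $\lambda_0=1$ and $\lambda_N=0$, we also obtain
\begin{equation} \label{eqn: Holder}
\sum_j\beta_j\le\Lambda,\qquad|\lambda_i-\lambda_j|\le\Lambda\sqrt{|i-j|/N}.
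\end{equation}

The next lemma says that a segment of the chain conducts like a separate chain held at the temperatures of its ends.

\begin{lemma} \label{lemma: series}
For $\ell\ge2$ and $1\le j\le N-1-\ell$,
$$\bigl|g(N)-g(\ell)(\lambda_j-\lambda_{j+\ell})\bigr|\le C(\beta_j+\beta_{j+\ell})\sqrt{g(\ell)} .$$
\end{lemma}

\textbf{Proof of Lemma \ref{lemma: series}.}

Regard the cells $j+1,\dots,j+\ell$ as a chain of length $\ell$, whose bath hits are their hits on disks $j$ and $j+\ell$. Call these left and right hits. Let $\tilde M$ be the matrix $M$ of this chain, and let $e$ and $e'$ be its first and last coordinate vectors. Let $\tilde Y_t$ be the submatrix of $Y_t$ on its coordinates. Define
$$Y_t^*=\sum_{\text{left hits }s>t}(\tilde M_{t,s-}^{\mathsf T}e)(\tilde M_{t,s-}^{\mathsf T}e)^{\mathsf T}.$$
This matrix follows the matrix evolution in reversed time. Let $D_s^*=Y_{s-}^*-Y_{s+}^*$ be its jumps at left and right hits.

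Since $\tilde M\to0$, at a left hit $s$ we have $\tr D_s^*=\sum_{s'}\langle e',\tilde M_{s,s'-}e\rangle^2$, where $s'$ runs over the later right hits. The same double sum, counted at $s'$, defines $g(\ell)$. So $\tr D^*$ has mean rate $g(\ell)$ at left hits. Since $\tr Y^*$ is stationary, it has mean rate $-g(\ell)$ at right hits.

The stationary process $\langle\tilde Y_t,Y_t^*\rangle$ changes only at left and right hits, by
$$\langle\tilde Y_{s+}-\tilde Y_{s-},Y_{s-}^*\rangle-\langle\tilde Y_{s+},D_s^*\rangle .$$
The jump of $\tilde Y$ is confined to one row and column. There $Y^*_{s-}$ agrees with $I$ at a left hit and with $0$ at a right hit. So the first term has mean rate $g(N)$. Writing $\lambda=\lambda_j$ at left hits and $\lambda=\lambda_{j+\ell}$ at right hits, we get
$$g(N)-g(\ell)(\lambda_j-\lambda_{j+\ell})=\E\sum_{s\in[0,1]}\langle\tilde Y_{s+}-\lambda,D_s^*\rangle .$$

Given the paths on $[0,1]$, the matrices $Y_0$ and $Y_1^*$ are independent. We may therefore replace $Y_{s+}$ by $y_{s+}$, and $D_s^*$ by its conditional mean $\bar D_s^*$. Identity \eqref{eqn: balance} used only stationarity and the Markov property. Applied to the reversed short chain, it gives $\E\sum\|\bar D_s^*\|^2\le2g(\ell)$. Each $\bar D_s^*$ is confined to one row and column, with index in $E_j$ or $E_{j+\ell}$. The Cauchy--Schwarz inequality finishes the proof. $\square$

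\subsection{Proof of Fourier's law} \label{subsect: Fourier}

Put $A(N)=Ng(N)$, and let $N^{1/4}\le\ell\le N^{1/2}$. Sum Lemma \ref{lemma: series} over $1\le j\le k$, where $k\le N-1-\ell$, and divide by $\ell g(\ell)$. By \eqref{eqn: Holder},
$$\frac1\ell\sum_{j=1}^k(\lambda_j-\lambda_{j+\ell})=\frac1\ell\sum_{i=1}^\ell(\lambda_i-\lambda_{k+i})=1-\lambda_k+O(\Lambda\sqrt{\ell/N}).$$
By \eqref{eqn: a priori} and \eqref{eqn: Holder}, the error terms add up to at most $\Lambda\ell^{-1/2}$. Hence
\begin{equation} \label{eqn: profile}
1-\lambda_k=\frac kN\,\frac{A(N)}{A(\ell)}+O(\Lambda\ell^{-1/2}).
\end{equation}

Take $k=N-1-\ell$, and pass to the billiard by \eqref{eqn: transfer}. For the billiard this gives
\begin{equation} \label{eqn: Cauchy}
A(N)/A(\ell)=1+O(\ell^{-1/2+\epsilon}),\qquad N^{1/4}\le\ell\le N^{1/2}.
\end{equation}
These errors are summable along $\ell,\ell^2,\ell^4,\dots$. So, for large $\ell$, $A$ converges along this sequence to a positive finite limit, equal to $A(\ell)(1+O(\ell^{-1/2+\epsilon}))$. Each such sequence meets $[N^{1/4},N^{1/2}]$ for all large $N$, so by \eqref{eqn: Cauchy} the limit does not depend on $\ell$. Call it $2\kappa$. This proves the formula for $J_N$.

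Now take $\ell=\lfloor\sqrt N\rfloor$ in \eqref{eqn: profile}, and use \eqref{eqn: Holder} for the last $\ell$ indices. We get $\lambda_k=1-k/N+O(N^{-1/4+\epsilon})$ for all $k$. For $a\in E_k$ we have $|\E (Y_0)_{aa}-\lambda_k|\le\beta_k\le\Lambda N^{-1/2}$. Together with \eqref{eqn: covariance} and \eqref{eqn: transfer}, this proves (ii). $\square$

\subsection{Dissipation controls gradients: proof of Prop.~\ref{prop: gradient}} \label{subsect: gradient}

Here $m$ is any large integer and $N\ge2$ is arbitrary. Put $Z=X'-U_{0,H}\cdot X$. There are at most $CH$ bath hits, so $\E\|Z\|^2\le CH\cD$. We will express the gradients of $X$ through the values of $Z$ on a few modified paths.

\medbreak

\textbf{Two rotations suffice.}

The reflections $S_j$ and $S_j'$ act on the coordinates $E_j$, and their mirrors meet at angle $\gamma$. So $R_j=(S_jS_j')^2$ is a rotation by $\pm4\gamma$ about $(\sqrt{I_p},\sqrt{I_d},\sqrt{I_p})$. The rotation $F_jR_jF_j$ has the same angle and a different axis.

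By the assumption on $\gamma$, a tensor of order at most $d$ fixed by one of these rotations is fixed by all rotations about its axis. A tensor fixed by both is therefore fixed by $SO(3)$. Under $SO(E_j)$, the tensors of order $d$ form an orthogonal sum of copies of $(\mathbb R^3)^{\otimes q}$ with $q\le d$. Hence, uniformly in $N$,
\begin{equation} \label{eqn: two rotations}
G_j(y)\le C\bigl(\|R_j\cdot y-y\|+\|F_jR_jF_j\cdot y-y\|\bigr).
\end{equation}

\medbreak

\textbf{The cost of inserting a word.}

Let $\mathsf v$ be a word of probability $p(\mathsf v)$. Choose, in any measurable way, an excursion that starts in a fixed interval of length $k\ge1$, and insert $\mathsf v$ before it, with new independent delays. Let $\mathsf v$ start at the old starting time plus a bounded amount that depends only on letters and delays. Then
\begin{equation} \label{eqn: insertion}
\text{the law of the new path is at most $Ck/p(\mathsf v)$ times the stationary law.}
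\end{equation}
Indeed, bound the chosen excursion by the sum over all excursions starting in the interval, and apply \eqref{eqn: Campbell}. The new letters are independent letters conditioned to spell $\mathsf v$, and $ds$ is translation invariant. Apply \eqref{eqn: Campbell} in reverse, noting that at most $Ck$ excursions start in the enlarged interval.

\medbreak

\textbf{Making a region quiet.}

Put $t=3t_0$, $\epsilon=m^{-K_1}$ and $k=\lceil K_2\log m\rceil$. The constant $K_1$ is chosen below. Then $K_2$ is chosen so large that every error of the form $Cke^{-ck}$ below is less than $\epsilon/10$. Let $n_*=\lceil k/\rho_*\rceil$, where $\rho_*$ is the duration of an excursion of $*^{\mathbb Z}$.

Write $z$ for the collection of paths. Given a disk $j$, we define $z^j$ by modifying each cell within distance $K_0k$ of $j$, where $K_0$ is a large constant. In such a cell we insert $12n_*$ stars before the first excursion that starts after $t+k$, keeping the remote past in place.

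We will also use the words $\su_L$, $\su_R$ and $\su_F*^{2k_0}\su_R$. Inserting one of them into $*^{\mathbb Z}$ delays the remote future by a constant. Let $\Theta$ be the finite set consisting of $0$, these three constants, their negatives and their differences. Call $j$ \emph{regular} if
\begin{itemize}
\item in every modified cell, the chosen excursion started before $t+2k$;
\item in $z^j$, no collision in a modified cell during $[t-m^3,t+m^3]$ is within $\epsilon$ of an endpoint of a window, or within time $\epsilon$ of $t$;
\item no time difference between such a collision and a collision in an adjacent cell is within $\epsilon$ of $\Theta$.
\end{itemize}

Under the stationary law, $j$ fails to be regular with probability at most $m^C\epsilon$, where $C$ does not depend on $K_1$. For the first condition this follows from the exponential tail of $h$. For the conditions on times, fix the adjacent paths and apply \eqref{eqn: Campbell} at the insertion point. Given the letters, each collision time is $s$ plus a constant, and $s$ is integrated against Lebesgue measure.

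For the condition on positions, apply \eqref{eqn: Campbell} in the same way. The conditioning on $h\le m$ can be dropped at cost $m^Ce^{-cm}$. By (H), the positions before the middle of the block of stars are within $\epsilon/10$ of those counted by the measures $\nu_q^-$. The later positions are within $\epsilon/10$ of those counted by the measures $\nu_q^+$. Only $|q|\le Cm^3$ occurs, so the bound follows from admissibility.

Regularity depends only on the paths after time $t_0$. By Lemma \ref{lemma: Doeblin} we can therefore fix $K_1$ so that, for every $j_0$,
\begin{equation} \label{eqn: regular}
\mathbb P\{\text{all $j$ with $|j-j_0|\le CH$ are regular}\mid\sigma_0\}\ge\tfrac12 .
\end{equation}

Let $j$ be regular. By (H), the insertions move the collisions before $t+k/2$ by less than $\epsilon/10$. So $z$ and $z^j$ have the same $\sigma_0$ and the same $U_{0,t}$. In $z^j$ the modified cells have no hits between $t+2k+C$ and $t+13k-C$.

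Put $t^-=t+3k$ and $t^+=t+12k$, and let $y$ be the value of $U_{0,t^-}\cdot X$ on $z^j$. By \eqref{eqn: locality} and \eqref{eqn: Givens},
\begin{equation} \label{eqn: quiet}
G_j(U_{0,t}\cdot X)\le Ck^2\max_{|i-j|\le Ck}G_i(y).
\end{equation}
We take $K_0$ so large that, for each $i$ in this maximum, those of the cells $i-1,\dots,i+2$ that exist are modified.

\medbreak

\textbf{The loop.}

Fix such an $i$, and let $\mathsf v$ be $\su_R$ or $\su_F*^{2k_0}\su_R$. Accordingly put $O=S_i$ or $O=S_iF_i$, and put $O'=S_i'$. Starting from $z^j$, define two paths for cell $i$ and two for cell $i+1$:
\begin{itemize}
\item $\alpha$ is the path of cell $i$ with $\mathsf v$ inserted after the first $7n_*$ new stars, keeping the remote past in place;
\item $\alpha'$ is the path of cell $i$ without this insertion, translated in time so that its remote future coincides with that of $\alpha$;
\item $\beta$ is the path of cell $i+1$;
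\item $\beta'$ is $\beta$ with $\su_L$ inserted after the first $5n_*$ new stars, keeping the remote past in place.
\end{itemize}
The word $\su_L$ occurs before $t+7k+C$, and $\mathsf v$ occurs after $t+8k-C$. So for the four pairs $(\alpha,\beta)$, $(\alpha',\beta)$, $(\alpha,\beta')$, $(\alpha',\beta')$, the matrix $U_{t^-,t^+}$ equals
$$VO,\qquad V,\qquad VOO',\qquad VO'$$
respectively, where $V$ is the product of the hits in the unmodified cells.

We claim that $\sigma_0$ and $U_{0,t^-}$ are the same for $z^j$, $(\alpha,\beta)$ and $(\alpha,\beta')$, and are the same for $(\alpha',\beta)$ and $(\alpha',\beta')$. Likewise, $\sigma_H$ and $U_{t^+,H}$ do not change when $\alpha$ is replaced by $\alpha'$.

Indeed, in each comparison only collisions within time $Cm^2$ of $t$ move at all. By (H), those in the relevant interval move by less than $\epsilon/10$. The time differences between adjacent cells are those of $z^j$ shifted by an element of $\Theta$, up to an error less than $\epsilon/2$. By regularity, neither the hits nor their order can change.

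Let $y'$ be the value of $U_{0,t^-}\cdot X$ for the pairs containing $\alpha'$. Let $\hat y$ and $\hat y'$ be the values of $(U_{t^+,H}V)^{-1}\cdot X'$ for the pairs containing $\beta$ and $\beta'$ respectively. Then
$$Z_1=\hat y-O\cdot y,\quad Z_2=\hat y-y',\quad Z_3=\hat y'-OO'\cdot y,\quad Z_4=\hat y'-O'\cdot y'$$
are the four values of $Z$, each transformed by an orthogonal matrix of range $CH$. Eliminating $y'$, $\hat y$ and $\hat y'$ gives
$$OO'\cdot y-O'O\cdot y=Z_4-Z_3+O'\cdot(Z_1-Z_2).$$
The left side is fixed by $P_{E_i}$, which commutes with $O'$. For the two choices of $\mathsf v$, the matrix $(O'O)^{-1}OO'$ equals $R_i$ and $F_iR_iF_i$. So \eqref{eqn: two rotations} and \eqref{eqn: locality} give
\begin{equation} \label{eqn: loop}
G_i(y)\le C\sum\|P_{E_i^{+CH}}Z\|,
\end{equation}
where the sum is over the eight modified collections of paths.

\medbreak

\textbf{Conclusion of the proof.}

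Each of these collections arises from $z$ by inserting a word of probability at least $e^{-Ck}$ into each of at most $Ck$ independent cells. By \eqref{eqn: insertion}, its law on the event that $j$ is regular is at most $e^{Ck^2}=\Lambda$ times the stationary law.

By \eqref{eqn: locality} and \eqref{eqn: Givens}, $G_{j_0}(X)\le CH^2\max_{|j-j_0|\le CH}G_j(U_{0,t}\cdot X)$. Since $X$ depends only on $\sigma_0$, we can combine this with \eqref{eqn: regular}, \eqref{eqn: quiet} and \eqref{eqn: loop} to obtain
$$\E\,G_{j_0}(X)^2\le\Lambda\,\E\|P_{E_{j_0}^{+CH}}Z\|^2 .$$
Summing over $j_0$ counts each entry of $Z$ at most $CH$ times. This proves (a).

For (b), note that given $\sigma_0$ there is a left bath hit $s\le H$ with probability at least $\frac12$, because the word $*^{2k_0}\su_L*^{2k_0}$ is likely to occur. On that event $\|P_{\{1\}}(U_{0,s}\cdot X)\|\le\sum\|D_{s'}\|$. The unit vector $U_{0,s}^{-1}e_1$ is supported in $W=\{1\}^{+CH}$, and an element of $SO(W)$ takes it to $e_1$. Hence $\|P_{\{1\}}X\|\le G_W(X)+\sum\|D_{s'}\|$, and (b) follows from (a) and \eqref{eqn: Givens}.

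For (c), let $W=E_j^{+CH}$, and let $\lambda(\sigma_0)$ be the mean of the diagonal entries of $X$ in $W$. Averaging over $SO(W)$ gives $\|P_W(X-\lambda)\|\le G_W(X)$. By \eqref{eqn: locality},
$$|X'_{2j,2j}-\lambda|\le G_W(X)+|Z_{2j,2j}| .$$
By \eqref{eqn: gap}, this bounds the variance of $\lambda$. Take $\lambda_j=\E\lambda$, sum over $j$, and use (a) and \eqref{eqn: Givens}. $\square$

\section{Local equilibrium} \label{sect: LTE}

By \eqref{eqn: covariance}, the angular velocities are Gaussian given the billiard states, with covariance bounded below. Part (iii) of Theorem \ref{thm: main} therefore follows from \eqref{eqn: transfer} and the next proposition.

\begin{proposition} \label{prop: LTE}
Under the assumption of Theorem \ref{thm: main}(iii), for every fixed $q$,
$$\max_{|a-b|\le q}\E\bigl|(Y_0)_{ab}-(1-a/n)\delta_{ab}\bigr|^2\to0\qquad\text{as }N\to\infty .$$
\end{proposition}

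\textbf{Proof of Prop.~\ref{prop: LTE}.}

By \eqref{eqn: gradients} and subsection \ref{subsect: Fourier}, the statement holds with $\psi(\sigma_0)$ in place of $Y_0$. It remains to treat $\xi=Y_0-\psi(\sigma_0)$, which has operator norm at most $1$. We apply Proposition \ref{prop: gradient} to the tensor $B(\sigma_0)=\E[\xi\otimes\xi\mid\sigma_0]$ of order four.

Put $\zeta=y_H-\psi(\sigma_H)$ and
$$B_t=M_{0,t}\cdot B(\sigma_0),\qquad B'=\E[B_H\mid\sigma_H],\qquad\Sigma=\E[\zeta\otimes\zeta\mid\sigma_H].$$
We have $Y_H-\psi(\sigma_H)=M_{0,H}\cdot\xi+\zeta$, and $\xi$ has mean zero given the paths on $[0,H]$. So $B(\sigma_H)=B'+\Sigma$. Bath hits act on $B_t$ as orthogonal projections. By stationarity,
$$\cD=\E\|B\|^2-\E\|B'\|^2=2\E\langle B',\Sigma\rangle+\E\|\Sigma\|^2\le2\E\langle B(\sigma_H),\Sigma\rangle .$$

Given $\sigma_H$, the quantity $\langle B(\sigma_H),\Sigma\rangle$ is an average of $\operatorname{Var}(\langle\xi',y_H\rangle\mid\sigma_H)$ over matrices $\xi'$ of operator norm at most $1$. The paths of the cells are independent given $\sigma_H$. Let $y_H^{(i)}$ be the result of resampling the path of cell $i$ under this conditional law. The Efron--Stein inequality gives
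$$\cD\le\sum_i\E\|y_H-y_H^{(i)}\|_{\mathrm{tr}}^2,$$
where $\|\cdot\|_{\mathrm{tr}}$ is the trace norm.

Both $y_H$ and $y_H^{(i)}$ are averages of $Y_H$ over the paths before time $0$. Give the other cells identical pasts. By Lemma \ref{lemma: Doeblin} in reversed time, the two pasts of cell $i$ can be made to agree before $-t_0$ with probability at least $1-e^{-m}$. In that case the two values of $Y_H$ differ only in the rows and columns with index in $W_i=\{2i-1\}^{+CH}$.

So $(1-P_{W_i})(y_H-y_H^{(i)})$ has trace norm at most $ne^{-m}$. The remaining part has rank at most $2|W_i|$. Since $y_H^{(i)}$ has the same law as $y_H$, the estimates \eqref{eqn: balance}--\eqref{eqn: a priori} give
$$\cD\le CH\sum_i\E\|P_{W_i}(y_H-\lambda_i)\|^2+CN^3e^{-2m}\le\Lambda/N .$$
By Proposition \ref{prop: gradient} and convexity, $\bar B=\E[\xi\otimes\xi]$ satisfies
\begin{equation} \label{eqn: fourth order}
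\sum_jG_j(\bar B)^2+\|P_{\{1\}}\bar B\|^2\le\Lambda/N .
\end{equation}

We first show that the local temperature does not fluctuate. Fix $a$. For $a'<a$, the quarter turn in the plane $(a',a'+1)$ exchanges the vectors $(\bar B_{a'a'bb})_{b>a}$ and $(\bar B_{a'+1,a'+1,b,b})_{b>a}$. Moving in this way from $a$ down to $1$, we get
$$\Bigl(\sum_{b>a}\bar B_{aabb}^2\Bigr)^{1/2}\le\|P_{\{1\}}\bar B\|+2\sum_jG_j(\bar B)\le\Lambda .$$
Let $W$ be an interval of $\ell=\lfloor N^{1/5}\rfloor$ coordinates, and let $\bar\xi=\ell^{-1}\sum_{a\in W}\xi_{aa}$. The last estimate gives $\E\bar\xi^2\le\Lambda\ell^{-1/2}$.

Finally, let $a,b\in W$, and let $O$ be Haar distributed on $SO(W)$. The submatrix of $\xi$ on $W$ has squared norm at most $\ell$. So, for fixed $\xi$, the entry $(O\cdot\xi)_{ab}$ has mean $\bar\xi\delta_{ab}$ and variance at most $C/\ell$. By \eqref{eqn: Givens} and \eqref{eqn: fourth order},
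$$\E\xi_{ab}^2=\bar B_{abab}\le G_W(\bar B)+\E(O\cdot\xi)_{ab}^2\le\Lambda\ell^2N^{-1/2}+\Lambda\ell^{-1/2}=N^{-1/10+o(1)} .$$
\begin{flushright}
$\square$
\end{flushright}

\end{document}
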